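\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\begin{center}
{\LARGE\bf Lelong sets of eigenclasses\\[2mm]
and automorphisms of K\"ahler threefolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract.}
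Let $f$ be an automorphism of a compact K\"ahler threefold $X$ whose first
and second dynamical degrees are different. We prove that $X$ is a
resolution of a torus quotient with isolated singularities, and that $f$
comes from an affine map of the torus. The proof constructs a big class out
of eigenvectors of $f$, and shows that this class vanishes on its own
Lelong set. As an application, all actions of $\Z^2$ of positive entropy on
K\"ahler threefolds, including rationally connected ones, come from tori.}

{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{Dynamical degrees}

\begin{definition}
Let $f$ be an automorphism of a compact K\"ahler manifold $X$. The
{\bf dynamical degree} $d_p(f)$ is the spectral radius of $f^*$ on
$H^{p,p}(X)$.
\end{definition}

\begin{theorem}[\cite{Gro,Yo}]\label{GY}
The topological entropy of $f$ equals $\max_p\log d_p(f)$. \qed
\end{theorem}

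On a threefold only $d_1$ and $d_2$ can differ from $1$. One has
$d_2(f)=d_1(f^{-1})$, $d_2\le d_1^2$ and $d_1\le d_2^2$.

\begin{definition}
A bimeromorphic self-map of $X$ is {\bf primitive} if it does not permute
the fibres of any dominant meromorphic map $X\dashrightarrow W$ with
$0<\dim W<\dim X$.
\end{definition}

\begin{theorem}[\cite{DN,DNT,OT}]\label{prim}
Dynamical degrees extend to meromorphic self-maps of manifolds
bimeromorphic to compact K\"ahler ones, and are preserved by generically
finite semi-conjugacies. A bimeromorphic self-map of a threefold with
$d_1\ne d_2$ is primitive, and so are its iterates. \qed
\end{theorem}

\subsection{Kummer examples}

\begin{definition}
An automorphism $f$ of $X$ is a {\bf Kummer example} if it is
bimeromorphically conjugate to an automorphism of $T/G$ induced by an
affine map of $T$. Here $T$ is a compact torus and $G$ a finite group.
\end{definition}

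Surfaces carry many automorphisms of positive entropy which are not Kummer
examples (\cite{Ca,Mc}). In dimension three, primitive automorphisms of
positive entropy have proved hard to find (\cite{Og,Le}). Oguiso and Truong
\cite{OT} produced them on a rational threefold and on a Calabi--Yau
threefold, using Theorem \ref{prim}. Their examples are Kummer, and so are
all the others known to us.

\begin{question}\label{Q}
Is every automorphism of a compact K\"ahler threefold with $d_1\neq d_2$ a
Kummer example?
\end{question}

There are several partial results. D.-Q.~Zhang \cite{Z1} reduced the study
of primitive automorphisms of projective threefolds to tori, weak
Calabi--Yau threefolds and rationally connected threefolds. Lesieutre
\cite{Le} ruled them out on iterated smooth blow-ups of $\mathbb P^3$,
among other varieties. Lo Bianco \cite{LB} showed that the Galois
conjugates of $d_1$ obey restrictions which hold on tori. The Kummer
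property was obtained for large groups of automorphisms: for lattices of
higher rank in \cite{CZ}, and for commutative groups of maximal rank in
\cite{Z2,Zho}, where rationally connected manifolds need additional
hypotheses. For a single automorphism, as far as we know, Question \ref{Q}
was open even on Calabi--Yau threefolds and on rational threefolds. We
answer it in general.

\begin{theorem}\label{main}
Let $f$ be an automorphism of a compact K\"ahler threefold $X$ with
$d_1(f)\neq d_2(f)$. Then there exist a three-dimensional compact torus
$T$, a finite group $G$ acting on $T$ freely outside of a finite set, and a
bimeromorphic morphism $X\to T/G$, such that $f$ descends to $T/G$ and is
induced there by an affine automorphism of $T$. The same holds, with the
same morphism, for every automorphism commuting with $f$.
\end{theorem}

Since $b_2(T)=15$, the numbers $d_1(f)$ and $d_2(f)$ have degree at most
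$15$ over $\Q$. We also obtain the three-dimensional case of the
classification problem for commutative groups of maximal rank, which goes
back to \cite{DS}.

\begin{corollary}\label{rank2}
Let $\Gamma\cong\Z^2$ act on a compact K\"ahler threefold $X$, with all
non-trivial elements of positive entropy. Then there is a
$\Gamma$-equivariant bimeromorphic morphism $X\to T/G$ as above, and
$\Gamma$ acts on $T/G$ by maps which lift to affine maps of $T$.
\end{corollary}

\begin{remark}
The hypothesis $d_1\ne d_2$ cannot be dropped, as products of a surface and
a curve show. We do not treat primitive automorphisms with $d_1=d_2$.
\end{remark}

\subsection{Lelong sets and parabolic classes}

One step of our proof resembles an idea of Verbitsky \cite{V}. He considers a
parabolic nef class on a hyperk\"ahler manifold, and shows that the Lelong
components of a nef current in this class are dominated by its powers.
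A product which vanishes in cohomology then vanishes on the Lelong
components, by positivity.

An automorphism of a threefold also has nef classes $D_+$, $D_-$ with
vanishing top power, namely its extremal eigenvectors. The vanishing of
products, which in \cite{V} comes from the Fujiki formula, now comes from
comparing eigenvalues. We find a third eigenvector $x$ such that
$B=aD_++bD_-+x$ is big for large $a,b$ (Section \ref{S3}). The Lelong set
$Z$ of a least singular K\"ahler current in $B$ is $f$-invariant, and
domination forces $B$ to vanish on it. Hence $B$ is nef, $Z$ can be
contracted to points, and the canonical class is supported on $Z$ (Section
\ref{S4}).

Nef and big sums of eigenvectors were used in \cite{CZ,Z2}, and the class
$D_++D_-$ in \cite{Le}. At this stage one would like to apply the Chern
class criterion for torus quotients (\cite{GKP}). However, the contracted
space is not known to be log terminal, or even K\"ahler. For surfaces, log
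terminality does fail in the examples of \cite{Mc} with an invariant cubic.
We use the dynamics instead, and prove that the tangent bundle is
semistable but not stable with respect to $B$ (Section \ref{S5}). This
yields a holomorphic $1$-form on a finite cover, and the torus is its
Albanese variety (Section \ref{S6}).

\section{K\"ahler threefolds: preliminary results}

\subsection{Positive classes}

Classes of top degree are identified with numbers. Pullbacks under
modifications are often omitted from the notation. For a surface
$S\subset X$, we denote by $\tilde S$ the minimal resolution of its
normalization.

For a nef class $D$ on a compact K\"ahler threefold, the form
$(y,y')\mapsto yy'D$ on $H^{1,1}(X,\R)$ has at most one positive
eigenvalue. It is non-degenerate when $D$ is K\"ahler. We use this as
follows.

\begin{theorem}[Hodge index theorem]\label{HI}
Let $D$, $L$ be nef classes with $LD\neq0$, and let $z\in H^{1,1}(X,\C)$
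satisfy $zLD=0$. Then $z\bar zD\le0$. In the case of equality, $zD$ is a
multiple of $LD$; if moreover $L^2D>0$, then $zD=0$. \qed
\end{theorem}

\begin{theorem}\label{pos}
Let $X$ be a compact K\"ahler threefold.
\begin{description}
\item[(i)] (\cite{Po}) If $A_1,A_2$ are nef and $A_1^3>3A_1^2A_2$, then
$A_1-A_2$ is big.
\item[(ii)] (\cite{DP}) Let $A$ be a K\"ahler class. A class $B$ is nef if
$B^kA^{p-k}[V]\ge0$ for all irreducible subvarieties $V$ and all
$1\le k\le p=\dim V$.
\item[(iii)] (\cite{Bo,De}) Let $B$ be big, and $Z(B)$ the intersection of
the Lelong sets $\{\nu>0\}$ of all K\"ahler currents in $B$. Then $Z(B)$ is
the Lelong set of one such current with analytic singularities. There is a
composition $\rho\colon X'\to X$ of blow-ups with smooth centres over
$Z(B)$ such that
\begin{equation}\label{dom}
\rho^*B=A+E,\qquad E=\sum a_jE_j,\quad a_j\in\Q_{>0}.
\end{equation}
Here $A$ is K\"ahler, and $\bigcup E_j=\rho^{-1}(Z(B))$ is a simple normal
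crossing divisor. \qed
\end{description}
\end{theorem}

If $D$ is nef, then $Z(B+D)\subset Z(B)$, because $D$ has smooth
representatives with arbitrarily small negative part.

\subsection{Eigenvalues}

\begin{definition}
A cohomology class has {\bf weight} $\zeta$ if it lies in the generalized
eigenspace of $f^*$ with eigenvalue $\zeta$. The space of real
$(1,1)$-classes of real weight $\zeta$ is denoted $V(\zeta)$.
\end{definition}

Weights multiply under the cup product, and a non-zero class of top degree
has weight $1$. In particular, the classes of weight $\zeta^{-1}$ in
$H^{2,2}$ are dual to $V(\zeta)$. The weights occurring in a periodic class
are roots of unity.

\begin{theorem}[see \cite{Ca}]\label{surf}
An automorphism of a compact K\"ahler surface either has zero entropy, with
all weights of modulus $1$, or has exactly two weights on $H^{1,1}$ off the
unit circle. In the second case they are simple, with nef eigenvectors
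$e_\pm$ satisfying $e_\pm^2=0$ and $e_+e_->0$. \qed
\end{theorem}

\subsection{Extension across isolated singularities}

\begin{theorem}\label{ext}
Let $Y$ be a connected normal compact complex space of dimension $3$, and
$\Sigma$ a finite set such that $U=Y\setminus\Sigma$ is smooth.
\begin{description}
\item[(i)] (Riemann, Levi, \cite{GR}) Holomorphic, meromorphic and
plurisubharmonic functions extend across the points of $\Sigma$. In
particular, holomorphic and plurisubharmonic functions on $U$ are constant.
\item[(ii)] (\cite{GR}) A finite unramified cover of $U$ extends to a
finite normal cover of $Y$.
\item[(iii)] Automorphisms and vector fields of $U$ extend to $Y$, and lift
to its functorial resolution.
\item[(iv)] (\cite{SS}) Holomorphic $1$-forms on $U$ extend to any
resolution of $Y$. \qed
\end{description}
\end{theorem}

\section{Three eigenclasses}\label{S3}

From now on $X$ and $f$ are as in Theorem \ref{main}. Put $\lambda=d_1(f)$,
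$\mu=d_2(f)$ and $\theta=\mu/\lambda$. Replacing $f$ by $f^{-1}$ if
necessary, we assume that $\mu>\lambda$, so that $1<\theta\le\lambda$. The
weights on $H^{2,2}(X)$ have moduli in $[\lambda^{-1},\mu]$.

\subsection{The parabolic eigenclasses}

By the Perron--Frobenius theorem there are non-zero nef classes $D_\pm$
with
\[
f^*D_+=\lambda D_+,\qquad f^*D_-=\mu^{-1}D_- .
\]
Set $L=D_++D_-$ and $\gamma=D_+D_-$, and fix a K\"ahler class $\omega$.

\begin{claim}\label{basic}
One has $D_-^2=0$, $V(\mu^{-1})=\R D_-$ and $L^3=3D_+\gamma$. The class
$\gamma$ does not vanish on $V(\theta)$. If $L^3=0$, then $D_+^2=0$ and
$L^2=2\gamma$.
\end{claim}

\begin{proof}
A product of two elements of $V(\mu^{-1})$ has weight
$\mu^{-2}<\lambda^{-1}$, so it is zero. By Theorem \ref{HI}, this space is
a line. The same theorem gives $\gamma\ne0$, since $D_+$ and $D_-$ are not
proportional. As $\gamma$ has weight $\theta^{-1}$, it pairs non-trivially
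with $V(\theta)$. The formula for $L^3$ follows from $D_+^3=0$.

Suppose that $L^3=0$ and $D_+^2\neq0$. Theorem \ref{HI}, applied to $z=D_-$
and the pair $(D_+,D_+)$, makes $\gamma$ a multiple of $D_+^2$. This is
impossible, because their weights differ.
\end{proof}

\begin{claim}\label{morse}
If $w\in H^{1,1}(X,\R)$ and $w\gamma>0$, then $NL+w$ is big for $N\gg0$.
\end{claim}

\begin{proof}
Write $w=A_1-A_2$ with $A_i$ K\"ahler. Then
\[
(NL+A_1)^3-3(NL+A_1)^2A_2=N^3L^3+3N^2L^2w+O(N).
\]
This is positive for large $N$, by Claim \ref{basic}. Now apply Theorem
\ref{pos}(i).
\end{proof}

\begin{lemma}\label{vert}
Assume that $L^3=0$. Let $z\in H^2(X,\C)$ be a non-zero class of pure Hodge
type and of weight $\zeta$, with $|\zeta|\ne1$. Suppose that $zL=0$ if $z$
has type $(1,1)$, and that $z\bar zL=0$ otherwise. Then $z\bar z$ is a
non-zero multiple of $\gamma$. In particular, $|\zeta|^2=\theta^{-1}$.
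\end{lemma}

\begin{proof}
Put $c=-z\bar z$ in type $(1,1)$, and $c=z\bar z$ otherwise. Then $cL=0$
and $c\omega>0$. We claim that $c$ is non-negative on big classes. For
types $(2,0)$ and $(0,2)$ this holds because $z\wedge\bar z$ is a positive
form.

Let $z$ have type $(1,1)$. By \eqref{dom}, a big class is the sum of a
class $\rho_*A$ and an effective divisor. Theorem \ref{HI} on $X'$ gives
$c\cdot\rho_*A\ge0$. Let $S$ be a prime divisor. If $L|_{\tilde S}\ne0$,
then $c[S]\geq0$ by the Hodge index theorem on $\tilde S$.

The prime divisors with $L|_{\tilde S}=0$ are permuted by $f$. Their
classes are linearly independent. Indeed, a relation $[F_1]=[F_2]$ between
effective combinations without common components gives $F_1^2\omega\ge0$
and $F_1L\omega=0$, whence $F_1=0$ by Theorem \ref{HI}. So there are
finitely many of them, they are periodic, and $c[S]=0$ because
$|\zeta|\ne1$. This proves the claim.

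By Claim \ref{morse}, $cw=c(NL+w)\ge0$ whenever $w\gamma>0$. Hence $c$ is a
multiple of $\gamma$.
\end{proof}

\subsection{The third eigenclass}

\begin{proposition}\label{third}
There is $x\in H^{1,1}(X,\R)$ with $f^*x=\theta x$ and $x\gamma>0$.
\end{proposition}

\begin{proof}
If $L^3>0$, then $D_+\gamma>0$, so $\theta=\lambda$ and we take $x=D_+$.
Assume that $L^3=0$.

{\bf Case 1: $\mu<\lambda^2$.} Let $z\in V(\theta)$ satisfy $z\gamma=0$.
Since $\theta^2\lambda\neq1$ and $\theta^2\neq\mu$, we have $z^2L=0$. By
Theorem \ref{HI}, $zL$ is a multiple of $\gamma$. The classes $zD_+$,
$zD_-$, $\gamma$ have distinct weights $\mu$, $\lambda^{-1}$,
$\theta^{-1}$, so $zL=0$. Lemma \ref{vert} gives $z=0$. Thus $V(\theta)$ is
a line, and Claim \ref{basic} concludes.

{\bf Case 2: $\mu=\lambda^2$, so that $\theta=\lambda$.} We first bound the
Jordan blocks by means of Galois conjugation, which was also used in this
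context in \cite{LB}. The number $\lambda$ is an algebraic unit, so it has
a conjugate $\lambda'$ with $|\lambda'|<1$. All weights on $H^2(X,\C)$ have
modulus at most $\lambda$; for $z\in H^{2,0}$ this is seen from
$z\bar z\neq0$. Hence $\lambda'\ne\lambda^{-2}$, since otherwise
$\lambda^4$ would also be conjugate to $\lambda$.

Let $W$ be the space of classes of weight $\lambda'$ and of a fixed Hodge
type. On $W$ consider the Hermitian form
\[
a(z)=z\bar zL=z\bar zD_+ .
\]
It is semi-definite; in type $(1,1)$ this follows from $z\gamma=0$. Let
$W_0$ be its kernel. If $z\in W_0$ has type $(1,1)$, then $zL$ is a
multiple of $\gamma$. The weights $\lambda\lambda'$ and
$\lambda^{-2}\lambda'$ differ from $\lambda^{-1}$, so $zL=0$. By Lemma
\ref{vert}, in every type the formula $z\bar z=a_0(z)\gamma$ defines a
definite Hermitian form $a_0$ on $W_0$.

The operator $\sqrt\lambda f^*$ preserves $a$ and $a_0$, so it is
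semisimple on $W/W_0$ and on $W_0$. Therefore the Jordan blocks of
$\lambda'$ on $H^2(X,\C)$ have size at most $2$. Since $f^*$ is defined
over $\Q$, the same holds for $\lambda$.

Take $x\in V(\lambda)$ with $x\gamma>0$, and put $z=\lambda^{-1}f^*x-x$.
Then $\lambda^{-n}f^{n*}x=x+nz$. The operator $\lambda^{-1}f^*$ fixes $D_+$
and preserves the form $yy'D_-$ on $V(\lambda)$. It follows that
\[
xzD_-=z^2D_-=zD_+D_-=0 .
\]
By Theorem \ref{HI}, $zD_-=\kappa\gamma$ for some $\kappa$, and multiplying
by $x$ gives $\kappa=0$. The class $zD_+$ has weight $\mu$ and is
orthogonal to $V(\mu^{-1})=\R D_-$, so it vanishes too. Thus $zL=0$, and
$z=0$ by Lemma \ref{vert}.
\end{proof}

Let $\cV$ be the span of $D_+$, $D_-$ and $x$. The numbers $\lambda$,
$\mu^{-1}$, $\theta$ are positive and different from $1$, and so are their
squares and pairwise products. Hence, for all $y,y'\in\cV$ and all periodic
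classes $\xi\in H^2(X)$ and $c\in H^4(X)$,
\begin{equation}\label{van}
\xi yy'=0,\qquad cy=0 .
\end{equation}

\section{The Lelong set of a big sum of eigenclasses}\label{S4}

\subsection{Vanishing on the Lelong set}

The class $B_{a,b}=aD_++bD_-+x$ is big for large $a$ and $b$, and
\begin{equation}\label{scale}
f^*B_{a,b}=\theta\,B_{\lambda a/\theta,\;b/(\mu\theta)} .
\end{equation}
The analytic sets $Z(B_{a,b})$ decrease in $a$ and in $b$. So there is
$N_0>0$ such that they all equal one set $Z$ for $a,b\ge N_0$. By
\eqref{scale}, $Z$ is $f$-invariant. Put $U=X\setminus Z$.

Fix a decomposition \eqref{dom} for $B_{N_0,N_0}$. Adding nef classes to
$A$, we obtain one for every $B=B_{a,b}$ with $a,b\ge N_0$, with the same
$X'$ and $E$. In this section $B$ is any of these classes.

\begin{theorem}\label{lelong}
The restriction of $f$ to $Z$ has zero topological entropy, and
$B|_{E_j}=0$ for all $j$.
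\end{theorem}

\begin{proof}
The components of $Z$ are periodic. If one of them is a curve, it carries
no entropy, and $B$ has degree $0$ on it by \eqref{van}.

Let $S$ be a two-dimensional component. Pushing \eqref{dom} forward gives
$B=P+F$, where $P=\rho_*A$ and $F$ is a divisor supported on $Z$. The
difference $\rho^*P-A$ is effective and $\rho$-exceptional, so
$P|_{\tilde S}$ is big.

Suppose that an iterate of $f$ has positive entropy on $\tilde S$, and let
$e_\pm$ be as in Theorem \ref{surf}. The weights of $\cV$ are off the unit
circle, so $B|_{\tilde S}=\alpha e_++\beta e_-$. Since $F$ is periodic, we
have $e_\pm F=0$, and therefore $e_\pm B=e_\pm P>0$. Thus $\alpha,\beta>0$
and $B^2[S]>0$, contrary to \eqref{van}.

So the entropy on $\tilde S$ is zero, and all weights there have modulus
$1$. Hence $B|_{\tilde S}=0$. In particular, $B$ has degree $0$ on every
curve in $Z$. Each $E_j$ either maps bimeromorphically onto some $S$, or
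maps to a curve or a point of $Z$. In all cases $B|_{E_j}=0$.
\end{proof}

\begin{corollary}\label{contr}
The class $B$ is nef on $X'$, and $B^2[D]>0$ for every prime divisor
$D\subset X'$ other than the $E_j$. There is a bimeromorphic morphism
$\pi\colon X'\to Y$ onto a normal compact complex space, which contracts
$\bigcup E_j$ to a finite set $\Sigma$ and identifies $U$ with
$Y\setminus\Sigma$. It factors through $X$.
\end{corollary}

\begin{proof}
Theorem \ref{lelong} gives $B^2=BA$. For a subvariety $V$ of dimension $p$
and $1\le k\le p$, we get
\[
B^kA^{p-k}[V]=BA^{p-1}[V]=(A+E)A^{p-1}[V].
\]
This number is zero if $V$ lies in some $E_j$, and positive otherwise. So
Theorem \ref{pos}(ii) applies.

Next, $-E|_{E_j}=A|_{E_j}$ is K\"ahler for all $j$. A multiple of $-E$ is
therefore ample on the support of $E$, and Grauert's criterion \cite{Gra}
provides $\pi$. The map $\pi$ is constant on the fibres of $\rho$, so it
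factors through $X$.
\end{proof}

\subsection{Classes supported on the Lelong set}

\begin{definition}
A class in $H^2(X',\R)$ is {\bf null} if it is a linear combination of the
$[E_j]$. A class on $X$ is null if its pullback is. Equivalently, it is a
combination of the divisorial components of $Z$.
\end{definition}

Null classes are annihilated by $B$. The next lemma is a special case of a
theorem of Hu and Xiao \cite{HX}. We include the short proof, in which a
vanishing product is split into terms of the same sign by \eqref{dom}.

\begin{lemma}\label{null}
If $y\in H^{1,1}(X',\R)$ satisfies $yB^2=y^2B=0$, then $y$ is null.
\end{lemma}

\begin{proof}
Theorem \ref{HI} gives $yB=0$. It also shows that the form $y^2A$ is
negative definite on the kernel of multiplication by $B$. Subtracting a
null class, we may therefore assume that $yA[E_j]=0$ for all $j$. The Hodge
index theorem on $E_j$ then gives $y^2[E_j]\le0$. In the identity
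\[
0=y^2B=y^2A+\sum a_j\,y^2[E_j]
\]
all terms are non-positive. Hence $y^2A=0$ and $y=0$.
\end{proof}

\begin{corollary}\label{chern}
The class $c_1(X')$ is null, and $c_2(X')B=0$.
\end{corollary}

\begin{proof}
By \eqref{van}, $c_1(X)B^2=c_1(X)^2B=c_2(X)B=0$. So $c_1(X)$ is null, and
hence so is $c_1(X')$. Blowing up a point does not change $c_2B$. Blowing
up a curve $C$ changes it by $B[C]$, which is zero for curves over $Z$.
\end{proof}

\begin{lemma}\label{fin}
Let $\cT$ be the tangent bundle of $X$ or of $X'$. There is a K\"ahler
class $\omega_0$ such that $\omega_0-c_1(F)$ is pseudoeffective for all
coherent subsheaves $F\subset\cT$. For each $c\in\R$, the classes $c_1(F)$
with $c_1(F)B^2\ge c$ form a finite set modulo null classes.
\end{lemma}

\begin{proof}
Let $r=\rk F$. A fixed smooth metric on $\Lambda^r\cT$ induces a singular
metric on $\det F$, with curvature bounded above independently of $F$. This
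proves the first assertion.

Let $R$ be a pseudoeffective class on $X'$. By Siu's decomposition,
$R=R'+\sum r_j[E_j]$, where $R'$ contains a positive current with zero
generic Lelong number along each $E_j$. Demailly's regularization
\cite{De} gives $R'A[E_j]\ge0$. Therefore
\[
RB^2=R'BA=R'A^2+R'AE\ge R'A^2 .
\]
A bound on $RB^2$ thus bounds the mass of $R'$, and so it bounds $R$ modulo
null classes. Apply this to $R=\omega_0-c_1(F)$. Since the null classes
form a rational subspace, integral classes are discrete in the quotient.
\end{proof}

\section{The tangent bundle}\label{S5}

Stability with respect to $B$ is defined by the degree $c_1(F)B^2$. The
bundle $\cT=TX'$ has degree $0$. Saturated subsheaves of $TX$ and of $TX'$
correspond to each other, and their first Chern classes differ by null
classes.

\subsection{Semistability}

\begin{proposition}\label{ss}
For $a,b\gg0$, the bundle $\cT$ is semistable with respect to $B_{a,b}$.
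\end{proposition}

\begin{proof}
We work on $X$, with subsheaves $F\subset TX$. Let $c\in H^{2,2}(X,\R)$ be
non-negative on pseudoeffective classes. Suppose that $f^{n*}c\to0$, either
as $n\to+\infty$ or as $n\to-\infty$. Since $f^{n*}F$ is again a subsheaf
of $TX$, Lemma \ref{fin} gives
\[
c_1(F)\,c=c_1(f^{n*}F)\cdot f^{n*}c\le\omega_0\cdot f^{n*}c\longrightarrow0 .
\]
So $c_1(F)\,c\le0$.

Let $B=B_{a,b}$ with $a,b\ge N_0$. The remark above applies to $c=D_-B$,
whose weights $\theta^{-1}$ and $\lambda^{-1}$ are less than $1$. It also
applies to both terms of
\[
D_+B=\gamma_++b\gamma,\qquad \gamma_+=aD_+^2+D_+x .
\]
Indeed, $D_+^2=0$ unless $\lambda^2=\mu$. So $\gamma_+$ is an eigenvector
of weight $\mu$, equal to $\lim\mu^{-n}f^{n*}(D_+B)$, and hence
non-negative on pseudoeffective classes.

Thus $c_1(F)D_\pm B\le0$. This means that $c_1(F)B_{a,b}^2$ is
non-increasing in $a$ and in $b$.

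Let $\Xi(a,b)$ be the set of classes $c_1(F)$ with $c_1(F)B_{a,b}^2>0$,
taken modulo null classes. These sets are finite by Lemma \ref{fin}, and
they decrease in $a$ and $b$. So they equal a fixed set $\Xi$ for
$a,b\gg0$. By \eqref{scale}, $f^*$ permutes $\Xi$.

For $\xi\in\Xi$, the bilinear form $\xi yy'$ on $\cV$ is then invariant
under an iterate of $f$. As in \eqref{van}, it must vanish, which
contradicts $\xi B_{a,b}^2>0$. Hence $\Xi$ is empty.
\end{proof}

We now fix $B$ as in Proposition \ref{ss}, and put $B_t=B+tA$. This class
is K\"ahler for $t>0$.

\begin{claim}\label{open}
Let $F_1\subset F_2\subset\cT$ be subsheaves such that $F_2/F_1$ is
torsion-free, of degree $0$ and $B$-stable. Then $F_2/F_1$ is $B_t$-stable
for all small $t>0$.
\end{claim}

\begin{proof}
By Lemma \ref{fin}, there is $\delta>0$ such that all non-zero subsheaves
of $F_2/F_1$ of smaller rank have $B$-degree at most $-\delta$. By the same
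lemma, their degrees against $BA$ and $A^2$ are bounded above. Now expand
$B_t^2$.
\end{proof}

\subsection{Stability would imply flatness}

We need a simple case of the Kobayashi--Hitchin correspondence for a nef
and big class; see \cite{Ji} for a general theory. The following
observation is used twice.

Each $y\in\Sigma$ has a neighbourhood $N\subset Y$ with sections
$s_1,\dots,s_l$ of $\cT$ on $\pi^{-1}(N)$ which generate $\cT$ over
$N\setminus y$. This holds because $\pi_*\cT$ is coherent.

\begin{claim}\label{sub}
Every saturated coherent subsheaf of $\cT|_U$ extends to a coherent
subsheaf of $\cT$.
\end{claim}

\begin{proof}
Three of the $s_j$ form a frame on a dense open subset of $N$. In this
frame, the ratios of the Pl\"ucker coordinates of the subsheaf are
meromorphic functions on $N\setminus y$. They extend to $N$ by Theorem
\ref{ext}(i), and hence to $\pi^{-1}(N)$.
\end{proof}

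\begin{proposition}\label{flat}
If $\cT$ is $B$-stable, then $TU$ carries a flat Hermitian metric.
\end{proposition}

\begin{proof}
{\bf Step 1: K\"ahler forms.} Let $\omega_A$ be a K\"ahler form in $A$, and
$\beta$ a smooth form in $B$. Write $\omega_A+[E]=\beta+dd^c\psi$. The
function $\psi$ is smooth on $U$ and tends to $-\infty$ along $E$. Choose
smooth functions $\phi_t$ with $\beta+t\omega_A+dd^c\phi_t>0$. As in
\cite[Subsection 3.2]{V}, we use a regularized maximum and set
\[
\omega_t=\beta+t\omega_A+dd^c\,{\max}_\varepsilon(\psi,\phi_t-C_t).
\]
This is a K\"ahler form in $B_t$. If the constants $C_t$ are large enough,
it equals $(1+t)\omega_A$ on compact sets which exhaust $U$ as $t\to0$.

{\bf Step 2: a flat limit.} By Claim \ref{open} and \cite{UY}, $\cT$ has a
Hermite--Einstein metric $h_t$ with respect to $\omega_t$. Its Einstein
constant $\kappa_t$ tends to $0$. By the Chern--Weil formula and Corollary
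\ref{chern}, its curvature $\Theta_t$ satisfies
\[
\int_{X'}|\Theta_t|^2\omega_t^3
=C_1(2c_2-c_1^2)B_t+C_2\kappa_t^2B_t^3\longrightarrow0 .
\]
The $\varepsilon$-regularity theorem for Yang--Mills connections
(\cite{UY,Na}) gives $\Theta_t\to0$ uniformly on compact subsets of $U$.
After passing to a subsequence and applying unitary gauge transformations,
the Chern connections converge smoothly on compact subsets to a flat
unitary connection on a bundle $\cE$ over $U$.

{\bf Step 3: a map to the limit.} Embed each $N$ in $\C^m$, with
coordinates $w$ centred at $y$, and fix a small $r>0$. Let $K\subset U$ be
the complement of the balls $\{|w|<r\}$. Fix a smooth metric $h_0$ on
$\cT$, and rescale $h_t$ so that the identity
$g_t\colon(\cT,h_0)\to(\cT,h_t)$ satisfies $\sup_K|g_t|=1$.

On each shell $r_0\le|w|\le r$, the function
\[
v_t=\log\sum|s_j|^2_{h_t}+|w|^2
\]
is plurisubharmonic for small $t$. Through a point $p$ of the shell passes
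the hyperplane section $\langle w,p\rangle=|p|^2$ of $N$, which avoids
$\{|w|<|p|\}$. The maximum principle on this section bounds $v_t(p)$ by
$\sup_{|w|=r}v_t$.

Hence the holomorphic maps $g_t$ are locally uniformly bounded on $U$. By
elliptic estimates, a subsequence converges locally uniformly to a
holomorphic map $g\colon\cT|_U\to\cE$. It is non-zero, because
$\sup_K|g|=1$.

{\bf Step 4: $g$ is an isomorphism.} Let $k$ be the generic rank of $g$.
Extend $\ker g$ to a saturated subsheaf $F\subset\cT$ by Claim \ref{sub},
and put $M=\det(\cT/F)$. Then $g$ induces a non-zero map
$g'\colon M|_U\to\Lambda^k\cE$. For a local frame $e$ of $M$, the function
$\log|g'(e)|^2$ is plurisubharmonic on $U$.

Some wedge product of the $s_j$ gives a non-zero section $s$ of $M$ on
$\pi^{-1}(N)$, and $|g'(s)|$ is bounded near $y$ by Theorem \ref{ext}(i).
Let $m_j$ be the order of $s$ along $E_j=\{z_j=0\}$. Then
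\[
\log|g'(e)|^2+\sum m_j\log|z_j|^2
\]
is locally bounded above outside of a subset of codimension $2$. It
therefore extends to a plurisubharmonic function. These functions define a
closed positive current $R$ in the class $-c_1(M)+\sum m_j[E_j]$, and
\[
0\le RB^2=-c_1(M)B^2=c_1(F)B^2 .
\]
By stability, $F=0$. So $k=3$ and $RB^2=0$.

If $\det g$ vanished somewhere on $U$, then $R$ would have a positive
Lelong number along a prime divisor $D$ meeting $U$, by Siu's theorem. Then
$R$ would dominate a positive multiple of $[D]$, and $RB^2>0$ by Corollary
\ref{contr}. Hence $g$ is an isomorphism.
\end{proof}

\begin{proposition}\label{notst}
The bundle $\cT$ is not $B$-stable.
\end{proposition}

\begin{proof}
Suppose it is stable, and let $h$ be a flat metric on $TU$. Then $f^*h$ is
flat as well. In local flat unitary frames for $h$ and for $f^*h$, the
identity map is given by a holomorphic matrix. Its squared Hilbert--Schmidt
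norm is a plurisubharmonic function on $U$, hence constant. So the matrix
is constant, and the endomorphism $h^{-1}f^*h$ is parallel.

Its eigenspaces form a holomorphic splitting of $TU$. They extend to
subsheaves of $\cT$ whose degrees add up to $0$. By stability there is only
one of them. Therefore $f^*h=c^2h$ for a constant $c>0$.

By Theorem \ref{GY} and the variational principle, $f$ has an ergodic
invariant probability measure $\nu$ of positive entropy. By Theorem
\ref{lelong}, $\nu(Z)=0$. Almost every orbit returns infinitely often to a
compact subset of $U$, on which $h$ is comparable to a metric of $X$. So
all Lyapunov exponents of $\nu$ equal $\log c$.

On the other hand, Ruelle's inequality \cite{Ru}, applied to $f$ and to
$f^{-1}$, requires a positive and a negative exponent. This is a
contradiction.
\end{proof}

\subsection{A null line bundle}

\begin{corollary}\label{line}
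There is a line bundle $M$ on $X'$ with $c_1(M)$ null, and a non-zero map
from $M$ to $TX'$ or to $\Omega^1X'$.
\end{corollary}

\begin{proof}
By Propositions \ref{ss} and \ref{notst}, $\cT$ has a filtration with at
least two quotients $G_i$, all torsion-free, $B$-stable and of degree $0$.
They are $B_t$-stable by Claim \ref{open}. The Bogomolov inequality
\cite{BS}, in the limit $t\to0$, and Theorem \ref{HI} give
\[
\operatorname{ch}_2(G_i)B\le\frac{c_1(G_i)^2B}{2\rk G_i}\le0 .
\]
The left-hand sides add up to $\operatorname{ch}_2(\cT)B=0$. Hence
$c_1(G_i)^2B=0$, and all $c_1(G_i)$ are null by Lemma \ref{null}.

As $\rk\cT=3$, the first or the last quotient has rank one. Take for $M$
the double dual of the first, or the dual of the last.
\end{proof}

\section{Construction of the torus}\label{S6}

\subsection{An irregular cover}

\begin{proposition}\label{cover}
There is a finite unramified Galois cover $U_1\to U$, to which all
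automorphisms of $U$ lift, with the following properties. Let $Y_1\to Y$ be
its normal extension, and $X_1$ the functorial resolution of $Y_1$. Then
$H^0(X_1,\Omega^1)\neq0$, and a non-zero holomorphic $3$-form on $X_1$ has
no zeros in $U_1$.
\end{proposition}

\begin{proof}
If $H^0(X,\Omega^1)\ne0$, take $U_1=U$. The divisor of a $3$-form on $X'$
has $B$-degree $0$, so it does not meet $U$, by Corollary \ref{contr}.

Otherwise the Picard group of $X'$ embeds in $H^2(X',\Z)$. The line bundles
$K_{X'}$ and $M$ have null classes, so suitable powers of them are of the
form $\mathcal O(\sum m_jE_j)$. They are therefore torsion on $U$, and
become trivial on a finite unramified cover. Since $\pi_1(U)$ is finitely
generated, we may take a cover $U_1$ defined by a characteristic subgroup.

Then $K_{U_1}$ is trivial, and holomorphic functions on $U_1$ are constant.
This proves the assertion about $3$-forms. Moreover, $f$ lifts to an
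automorphism $f_1$ of $X_1$. The manifold $X_1$ is bimeromorphic to a
compact K\"ahler manifold, and $f_1$ is primitive by Theorem \ref{prim}.

By Corollary \ref{line}, $U_1$ carries a non-zero $1$-form or a non-zero
vector field. In the second case the group $\operatorname{Aut}^0(X_1)$ is
non-trivial, by Theorem \ref{ext}(iii). By Fujiki's theorem \cite{Fu}, the
closures of its general orbits are the fibres of a meromorphic map. This
map is preserved by $f_1$, so the general orbit is open.

Choose three vector fields which are independent at some point. Their wedge
product is a non-zero section of the trivial bundle $K_{U_1}^{-1}$, so it
has no zeros. The dual frame consists of holomorphic $1$-forms.

In both cases $U_1$ has a non-zero $1$-form. It extends to $X_1$ by Theorem
\ref{ext}(iv).
\end{proof}

\subsection{The Albanese map}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be the Galois group of $U_1\to U$, let $f_1$ be a lift of $f$ to
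$X_1$, and let $\alpha\colon X_1\to T$ be the Albanese map. It is
equivariant with respect to an affine automorphism $g$ of $T$. Since $f_1$
is primitive and $\alpha$ is not constant, its image has dimension $3$.

So a product of three holomorphic $1$-forms is non-zero, and it has no
zeros in $U_1$. Every pluricanonical form is then a constant multiple of a
power of this product, and $X_1$ has Kodaira dimension $0$. By Kawamata's
theorem \cite{Ka}, $\alpha$ is surjective with connected fibres. It is
therefore bimeromorphic. Being unramified on $U_1$, it identifies $U_1$
with the complement of a $g$-invariant analytic set $\Delta\subset T$.

We claim that $g$ has no periodic subvariety $V$ of dimension $1$ or $2$.
The iterates of $g$ are primitive, so their linear parts preserve no
non-zero proper subtorus. Hence $V$ has finite stabilizer in $T$, and is of
general type (\cite{Ue}). Some iterate of $g$ is then the identity on $V$.
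Its linear part is the identity on the subtorus generated by $V-V$, which
must be all of $T$. This is absurd.

Thus $\Delta$ is finite. Both $Y_1$ and $T$ are normal compactifications of
$U_1$ by finite sets, so $Y_1\cong T$ and $Y\cong T/G$. The group $G$ acts
freely on $U_1$. The required morphism $X\to Y$ is given by Corollary
\ref{contr}.

Finally, $Z$ has no isolated points, since it is the null locus of a nef
and big class (\cite{CT}). By the claim above, $Z$ is then the union of all
$f$-periodic subvarieties of dimension $1$ or $2$. An automorphism
commuting with $f$ therefore preserves $U$. It lifts to $U_1$ and extends
to $T$, where it is affine.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank2}]
By \cite{DS}, there are nef classes $D_1,D_2,D_3$ with $D_1D_2D_3>0$ and
$g^*D_i=e^{\chi_i(g)}D_i$ for all $g\in\Gamma$. Moreover,
$(\chi_1,\chi_2,\chi_3)$ maps $\Gamma$ onto a lattice in the plane
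$\sum\chi_i=0$. Since $\sum D_i$ is big,
\[
\log d_1(g)=\max_i\chi_i(g),\qquad \log d_2(g)=-\min_i\chi_i(g).
\]
These numbers differ when no $\chi_i(g)$ vanishes, and a lattice contains
such elements. Apply Theorem \ref{main} to one of them.
\end{proof}

{\small
\begin{thebibliography}{DNT}
\bibitem[BS]{BS} S.~Bando, Y.-T.~Siu, {\em Stable sheaves and
Einstein--Hermitian metrics}, in: Geometry and analysis on complex
manifolds, World Scientific, 1994.
\bibitem[Bo]{Bo} S.~Boucksom, {\em Divisorial Zariski decompositions on
compact complex manifolds}, Ann. Sci. ENS 37 (2004).
\bibitem[Ca]{Ca} S.~Cantat, {\em Dynamics of automorphisms of compact
complex surfaces}, in: Frontiers in complex dynamics, Princeton, 2014.
\bibitem[CZ]{CZ} S.~Cantat, A.~Zeghib, {\em Holomorphic actions, Kummer
examples, and Zimmer program}, Ann. Sci. ENS 45 (2012).
\bibitem[CT]{CT} T.~Collins, V.~Tosatti, {\em K\"ahler currents and null
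loci}, Invent. Math. 202 (2015).
\bibitem[De]{De} J.-P.~Demailly, {\em Regularization of closed positive
currents and intersection theory}, J. Algebraic Geom. 1 (1992).
\bibitem[DP]{DP} J.-P.~Demailly, M.~P\u aun, {\em Numerical
characterization of the K\"ahler cone of a compact K\"ahler manifold},
Ann. of Math. 159 (2004).
\bibitem[DN]{DN} T.-C.~Dinh, V.-A.~Nguy\^en, {\em Comparison of dynamical
degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86
(2011).
\bibitem[DNT]{DNT} T.-C.~Dinh, V.-A.~Nguy\^en, T.~T.~Truong, {\em On the
dynamical degrees of meromorphic maps preserving a fibration}, Commun.
Contemp. Math. 14 (2012).
\bibitem[DS]{DS} T.-C.~Dinh, N.~Sibony, {\em Groupes commutatifs
d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte}, Duke Math. J.
123 (2004).
\bibitem[Fu]{Fu} A.~Fujiki, {\em On automorphism groups of compact K\"ahler
manifolds}, Invent. Math. 44 (1978).
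\bibitem[Gra]{Gra} H.~Grauert, {\em \"Uber Modifikationen und exzeptionelle
analytische Mengen}, Math. Ann. 146 (1962).
\bibitem[GR]{GR} H.~Grauert, R.~Remmert, {\em Plurisubharmonische
Funktionen in komplexen R\"aumen}, Math. Z. 65 (1956); {\em Komplexe
R\"aume}, Math. Ann. 136 (1958).
\bibitem[GKP]{GKP} D.~Greb, S.~Kebekus, T.~Peternell, {\em \'Etale
fundamental groups of Kawamata log terminal spaces, flat sheaves, and
quotients of abelian varieties}, Duke Math. J. 165 (2016).
\bibitem[Gro]{Gro} M.~Gromov, {\em On the entropy of holomorphic maps},
Enseign. Math. 49 (2003).
\bibitem[HX]{HX} J.~Hu, J.~Xiao, {\em Numerical characterization of the
hard Lefschetz classes of dimension two, I}, arXiv:2309.05008.
\bibitem[Ji]{Ji} S.~Jinnouchi, {\em The Kobayashi--Hitchin correspondence
for nef and big classes}, arXiv:2603.10312.
\bibitem[Ka]{Ka} Y.~Kawamata, {\em Characterization of abelian varieties},
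Compositio Math. 43 (1981).
\bibitem[Le]{Le} J.~Lesieutre, {\em Some constraints on positive entropy
automorphisms of smooth threefolds}, Ann. Sci. ENS 51 (2018).
\bibitem[LB]{LB} F.~Lo Bianco, {\em On the cohomological action of
automorphisms of compact K\"ahler threefolds}, Bull. Soc. Math. France 147
(2019).
\bibitem[Mc]{Mc} C.~McMullen, {\em Dynamics on blowups of the projective
plane}, Publ. Math. IH\'ES 105 (2007).
\bibitem[Na]{Na} H.~Nakajima, {\em Compactness of the moduli space of
Yang--Mills connections in higher dimensions}, J. Math. Soc. Japan 40
(1988).
\bibitem[Og]{Og} K.~Oguiso, {\em Some aspects of explicit birational
geometry inspired by complex dynamics}, Proceedings of the ICM, Seoul,
2014.
\bibitem[OT]{OT} K.~Oguiso, T.~T.~Truong, {\em Explicit examples of
rational and Calabi--Yau threefolds with primitive automorphisms of
positive entropy}, J. Math. Sci. Univ. Tokyo 22 (2015).
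\bibitem[Po]{Po} D.~Popovici, {\em Sufficient bigness criterion for
differences of two nef classes}, Math. Ann. 364 (2016).
\bibitem[Ru]{Ru} D.~Ruelle, {\em An inequality for the entropy of
differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978).
\bibitem[SS]{SS} D.~van Straten, J.~Steenbrink, {\em Extendability of
holomorphic differential forms near isolated hypersurface singularities},
Abh. Math. Sem. Univ. Hamburg 55 (1985).
\bibitem[Ue]{Ue} K.~Ueno, {\em Classification theory of algebraic varieties
and compact complex spaces}, Lecture Notes in Math. 439, 1975.
\bibitem[UY]{UY} K.~Uhlenbeck, S.-T.~Yau, {\em On the existence of
Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure
Appl. Math. 39 (1986).
\bibitem[V]{V} M.~Verbitsky, {\em Parabolic nef currents on hyperk\"ahler
manifolds}, arXiv preprint, 2009.
\bibitem[Yo]{Yo} Y.~Yomdin, {\em Volume growth and entropy}, Israel J.
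Math. 57 (1987).
\bibitem[Z1]{Z1} D.-Q.~Zhang, {\em Dynamics of automorphisms on projective
complex manifolds}, J. Differential Geom. 82 (2009).
\bibitem[Z2]{Z2} D.-Q.~Zhang, {\em $n$-dimensional projective varieties
with the action of an abelian group of rank $n-1$}, Trans. Amer. Math. Soc.
368 (2016).
\bibitem[Zho]{Zho} G.~Zhong, {\em Compact K\"ahler threefolds with the
action of an abelian group of maximal rank}, Proc. Amer. Math. Soc. 150
(2022).
\end{thebibliography}
}

\end{document}
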